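# Singular values and periodic eigenvalues of fiber-bunched cocycles without typicality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Park proved that, for a typical fiber-bunched cocycle, the singular values along any orbit segment agree up to bounded factors with the eigenvalue moduli of a shadowing periodic orbit. We prove a form of this theorem for every cocycle with Hölder holonomies, and we determine exactly when Park's original estimate holds. Consequently, a uniform periodic Lyapunov gap implies domination for every fiber-bunched cocycle in every dimension. This answers a question of Velozo and removes the strong bunching hypothesis from a recent theorem of Backes. We also remove typicality from Park's theorem on the Lyapunov spectrum. Finally, we construct an irreducible fiber-bunched cocycle that violates Park's estimate and is not spannable, which answers a question of Bochi and Garibaldi.

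## 1. Introduction

### Setting

Let $\sigma:\Sigma\to\Sigma$ be a transitive two-sided subshift of finite type, with metric $2^{-\min\{|i|:\,x_i\ne y_i\}}$. The sets $W^s_{loc}(x)$ and $W^u_{loc}(x)$ consist of the points agreeing with $x$ at all $i\ge0$ and at all $i\le 0$, respectively. Throughout, **Hölder means Hölder with some positive exponent**, which may vary from one object to another.

A *cocycle* is a Hölder map $A:\Sigma\to GL_d(\mathbb R)$, acting on the bundle $V=\Sigma\times\mathbb R^d$. Put $A^n(x)=A(\sigma^{n-1}x)\cdots A(x)$. For a matrix $g$, let $\mu(g)$ and $\chi(g)$ be the vectors of logarithms of its singular values and of its eigenvalue moduli, in nonincreasing order. A point $x$ is *regular* if $\lambda(A,x)=\lim_{n\to\infty}\frac1n\mu(A^n(x))$ exists. If $\sigma^mq=q$, then $\lambda(A,q)=\frac1m\chi(A^m(q))$.

An $\alpha$-Hölder cocycle is *$\kappa$-bunched* if, for some $N\ge1$ and all $x$,
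$$\|A^N(x)\|\,\|A^N(x)^{-1}\|<2^{\kappa\alpha N}.$$
*Fiber-bunched* means $\kappa=1$. For $d\geq3$, *strongly bunched* means $\kappa=1/3$.

An *$s$-holonomy* is a family of isomorphisms $H^s_{x,y}:V_x\to V_y$, defined for $y\in W^s_{loc}(x)$ and Hölder in $(x,y)$, such that
$$H^s_{x,x}=I,\qquad H^s_{y,z}H^s_{x,y}=H^s_{x,z},\qquad A(y)H^s_{x,y}=H^s_{\sigma x,\sigma y}A(x).$$
The last identity extends the family to the global stable sets $W^s(x)$. A $u$-holonomy is defined by reversing time. We say that $A$ *has holonomies* if it admits one of each. All fiber-bunched cocycles and all locally constant cocycles have holonomies (§2).

A *$k$-closing* of $(x,n)$, where $n\geq1$, is a pair $(q,m)$ with
$$\sigma^mq=q,\qquad n\le m\le n+k,\qquad q_i=x_i\ \ (0\le i\le n).$$
Park's estimate is the following property.

> **(P)** There are $C,k$ such that every $(x,n)$ has a $k$-closing $(q,m)$ with $\|\mu(A^n(x))-\chi(A^m(q))\|\le C$.

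A cocycle with holonomies is *1-typical* if there are a periodic point $p=\sigma^\ell p$ and a homoclinic point $z\in W^s(p)\cap W^u(p)$ with two properties. First, the eigenvalues of $P=A^\ell(p)$ have pairwise distinct moduli. Second, all minors of $\psi=H^s_{z,p}H^u_{p,z}$ in an eigenbasis of $P$ are nonzero. A fiber-bunched cocycle is *typical* if all its exterior powers are 1-typical for the canonical holonomies, with the same $p,z$.

### Previous results

Park [P] proved (P) for typical cocycles over mixing subshifts. His theorem is modelled on a result of Benoist [Be] for reductive semigroups, which rests on [AMS]. For typical cocycles, he deduced that the pointwise Lyapunov spectrum is the closure of the periodic one. For general Hölder cocycles, Kalinin [K] approximates the exponents of ergodic measures by periodic ones, but this gives no bounded-error estimate along arbitrary orbit segments.

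Velozo [V, Question 1] asked whether a uniform Lyapunov gap implies domination for fiber-bunched cocycles in any dimension. This implication is known for:

- fiber-bunched cocycles with $d=2$ [V];
- locally constant cocycles (Kassel–Potrie [KP]);
- typical cocycles [P];
- cocycles with nearly constant periodic data (DeWitt–Gogolev [DG]);
- strongly bunched cocycles (Backes [Ba], September 2026).

It is false for general Hölder cocycles [V].

### New results

A *subcocycle* is an invariant Hölder subbundle. A nonzero cocycle is *simple* if it has no proper nonzero subcocycle. It is *semisimple* if it is a direct sum of simple subcocycles. A *composition series* is a maximal chain of subcocycles $0=F_0\subsetneq\dots\subsetneq F_r=V$. Its *factors* are the simple cocycles $A_a$ induced on $F_a/F_{a-1}$.

**Theorem 1.** *If $A$ has holonomies, then every factor of a composition series has holonomies. Up to order and Hölder conjugacy, the factors do not depend on the series.*

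We can therefore define the *semisimplification* $A_{ss}=A_1\oplus\dots\oplus A_r$. It has the same periodic eigenvalues as $A$.

**Theorem 2 (main theorem).** *Let $A$ be any cocycle with holonomies.*

*(a) There are $C,k$ such that every $(x,n)$ has a $k$-closing $(q,m)$ with*
$$\|\mu(A_{ss}^n(x))-\chi(A^m(q))\|\le C.$$
*For finitely many such cocycles, one closing can be chosen to work for all of them.*

*(b) Property (P) holds if and only if $\sup_{x,n\ge1}\|\mu(A^n(x))-\mu(A^n_{ss}(x))\|<\infty$. In particular, it holds whenever $A$ is semisimple.*

*(c) Every 1-typical cocycle is semisimple.*

Park's theorem is thus a special case, and his hypotheses on exterior powers are unnecessary.

**Theorem 3.** *Let $A$ have holonomies. Suppose that $\lambda_i(A,q)-\lambda_{i+1}(A,q)\ge c>0$ for all periodic points $q$. Then $A$ has a dominated splitting of index $i$. The same holds for every fiber-bunched $GL_d(\mathbb R)$-cocycle over a transitive Anosov diffeomorphism.*

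**Theorem 4.** *If $A$ has holonomies, then*
$$\{\lambda(A,x):x\text{ regular}\}=\overline{\{\lambda(A,q):q\text{ periodic}\}}.$$

A fiber-bunched $\alpha$-Hölder cocycle is *irreducible* if it has no proper nonzero invariant subbundle that is Hölder with the same exponent $\alpha$. This is weaker than simplicity. It is *spannable* if, for all $x,y$ and $0\ne v\in V_x$, the vectors
$$H^s_{\sigma^nz,y}A^n(z)H^u_{x,z}v\qquad(n\ge0,\ z\in W^u(x),\ \sigma^nz\in W^s(y))$$
span $V_y$, where the holonomies are the canonical ones. Bochi and Garibaldi [BGa, Theorem 3.7] proved that irreducible strongly bunched cocycles are spannable. They asked whether strong bunching is needed there. The next theorem shows that fiber bunching does not suffice. It also shows that the direct analogue of Benoist's theorem is false.

**Theorem 5.** *For every $\alpha\in(0,1]$ and $\kappa\in(\frac12,1]$, there is an irreducible, $\kappa$-bunched, $\alpha$-Hölder cocycle $A:\{0,1\}^{\mathbb Z}\to GL_3(\mathbb R)$ that is not spannable and does not satisfy (P).*

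Passing to a semisimplification follows the strategy of [KP] in the locally constant case. Spans of holonomy paths come from [BGa]. The main new step is to split along Hölder subbundles that the given holonomies need not preserve, and to show that the pieces acquire holonomies of their own. A trace argument then replaces the construction of proximal maps.

## 2. Preliminaries

Hölder subbundles and quotient bundles over $\Sigma$ have global Hölder frames, obtained by patching local frames over a partition into cylinders. So subcocycles and their quotients are again cocycles. In a frame adapted to a composition series, $A$ is block upper triangular with block diagonal part $A_{ss}$. A change of frame alters $\mu(A^n(x))$ by a bounded amount.

Kernels and images of Hölder bundle maps of constant rank are Hölder subbundles. Holonomies pass to direct sums, duals, tensor products and exterior powers. We write $\lesssim$ and $\asymp$ for comparison up to uniform positive factors, and $\rho$ for the spectral radius.

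**Canonical holonomies.** For a fiber-bunched cocycle, $A^n(y)^{-1}A^n(x)$ converges on local stable sets with uniform error $O(\theta^n)$, for some $\theta<1$; see [BGV, KS]. The same is clear for locally constant cocycles. The $n$-th term has $\alpha$-Hölder constant $O(K^n)$ in $(x,y)$, for some $K>1$. Hence the limit varies by $O(\theta^n+K^n\delta^\alpha)$ between pairs at distance $\delta$. Taking $n$ to be a small multiple of $\log(1/\delta)$ shows that the limit is Hölder. This limit is the canonical $s$-holonomy. The unstable case is symmetric.

**Distortion.** Let $A$ have holonomies, and suppose $x_i=y_i$ for $0\le i\le n$. If $z$ has the past of $y$ and the future of $x$, then
$$A^n(y)=H^u_{\sigma^nz,\sigma^ny}\,H^s_{\sigma^nx,\sigma^nz}\,A^n(x)\,H^s_{z,x}\,H^u_{y,z}.\tag{1}$$
In particular, $\|\wedge^tA^n(x)\|\asymp\|\wedge^tA^n(y)\|$ for every $t$.

**Paths.** A *word from $x$ to $y$* is an admissible word $w=w_0\dots w_n$ with $w_0=x_0$ and $w_n=y_0$. Its length is $|w|=n\ge0$. Words are concatenated by identifying their common endpoint.

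Let $z=z(x,w,y)$ be the point with the past of $x$, with $z_0\dots z_n=w$, and with $\sigma^nz\in W^s_{loc}(y)$. Define
$$B_{x,y}(w)=H^s_{\sigma^nz,y}\,A^n(z)\,H^u_{x,z}.$$
For fixed $w$, this is Hölder in $(x,y)$. Let $w^+$ denote $w$ followed by the symbol $y_1$. For $y'\in W^s_{loc}(y)$, the holonomy identities give
$$H^s_{y,y'}B_{x,y}(w)=B_{x,y'}(w),\qquad A(y)B_{x,y}(w)=B_{x,\sigma y}(w^+).\tag{2}$$

## 3. Composition factors

In Lemmas 3.1–3.3 and Proposition 3.4, cocycles carry a fixed $s$-holonomy $H$, and no $u$-holonomy is needed. A subcocycle is *$s$-invariant* if $H$ preserves it. Each statement has a $u$-version, obtained by reversing time.

**Lemma 3.1.** *Let $E(x)\subset V_x$ be subspaces such that:*

1. *every vector of $E(x)$ extends to a Hölder section of $E$ near $x$;*
2. *$A(x)E(x)\subset E(\sigma x)$;*
3. *$H_{x,y}E(x)=E(y)$ for $y\in W^s_{loc}(x)$.*

*Then $E$ is an $s$-invariant subcocycle.*

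*Proof.* By condition 1, the set $O$ where $\dim E$ is maximal is open. Given $x$, transitivity provides $x'\in O$ and $n\ge0$ with $\sigma^nx'\in W^s_{loc}(x)$. Conditions 2 and 3 give $x\in O$. So $\dim E$ is constant, and condition 1 supplies local Hölder frames. ∎

A *morphism* is a Hölder bundle map commuting with the cocycles and their $s$-holonomies. Lemma 3.1, applied to the image, shows that morphisms have constant rank. In particular, sums and intersections of $s$-invariant subcocycles are $s$-invariant subcocycles.

**Lemma 3.2.** *Let $L\subset V$ be a subcocycle of rank one. There is an $s$-invariant subcocycle $N$ such that:*

*(i) $L\cap N=0$, and $L\oplus N$ is $s$-invariant;*

*(ii) if $T\subset L\oplus N$ is a subcocycle with $T(x)\not\subset N(x)$ for all $x$, then $L\subset T$.*

*Proof.* A cocycle of rank one is fiber-bunched, so $L$ has its own $s$-holonomy $h$. For $v\in L(x)$ and $y\in W^s(x)$, put
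$$e_y(v)=H_{y,x}h_{x,y}v-v\in V_x.$$
Let $N(x)$ be the span of these vectors. For $x'\in W^s(x)$ and $v'=h_{x,x'}v$, we have
$$A(x)e_y(v)=e_{\sigma y}(A(x)v),\qquad H_{x,x'}e_y(v)=e_y(v')-e_x(v'),\qquad H_{x,x'}v=v'+e_x(v').\tag{3}$$

Suppose that $y_i=x_i$ for $i\ge m$, where $m\geq0$. For $\tilde x$ near $x$, let $\tilde y$ agree with $y$ at $i\le m$ and with $\tilde x$ at $i\ge m$. Extend $v$ to a Hölder section of $L$. Then $\tilde x\mapsto e_{\tilde y}(v(\tilde x))$ is a local Hölder section of $N$. By Lemma 3.1 and (3), $N$ is an $s$-invariant subcocycle, and $H$ preserves $L+N$.

The points $\sigma^nx$ and $\sigma^ny$ approach each other exponentially, and $H,h$ are Hölder. So the first identity in (3) gives
$$\|A^n(x)e_y(v)\|\le C_m\theta^n\|A^n(x)v\|,$$
where $\theta<1$ is fixed and $C_m$ depends only on $m$. By compactness, finitely many cylinders cover $\Sigma$, each carrying a frame of $N$ made of the sections above. Therefore
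$$\|A^n(x)|_{N(x)}\|\le C\theta^n\|A^n(x)|_{L(x)}\|\qquad(x\in\Sigma,\ n\ge0).\tag{4}$$
This forces $L\cap N=0$ and proves (i).

For (ii), the projection $T\to L$ along $N$ is onto in every fiber. By compactness, there is $K$ such that every $v\in L$ has a lift $v+w\in T$ with $w\in N$ and $\|w\|\le K\|v\|$. Apply this at $\sigma^{-n}x$ and push forward by $A^n$. By (4), a unit vector of $L(x)$ lies within $KC\theta^n$ of $T(x)$. Let $n\to\infty$. ∎

**Lemma 3.3.** *If $F$ is any subcocycle and $S$ is an $s$-invariant subcocycle, then $\dim(F(x)\cap S(x))$ is constant. Hence $F\cap S$ is a subcocycle.*

*Proof.* First let $F=L$ have rank one, and take $N$ from Lemma 3.2. Both $T=S\cap(L\oplus N)$ and $S\cap N$ are subcocycles. If $L(x)\subset S(x)$ at one point, then $\dim T>\dim(S\cap N)$ there, and hence everywhere. Lemma 3.2(ii) gives $L\subset S$.

Now let $F$ have rank $f\ge1$. For $1\le j\le f$, the image $S^{(j)}$ of $\wedge^jS\otimes\wedge^{f-j}V$ in $\wedge^fV$ is an $s$-invariant subcocycle. A basis adapted to both $F(x)$ and $S(x)$ shows that
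$$\dim(F(x)\cap S(x))\ge j\iff \wedge^fF(x)\subset S^{(j)}(x).$$
By the rank-one case, the right-hand condition does not depend on $x$. ∎

Call $V$ *$s$-semisimple* if it is a direct sum of $s$-invariant subcocycles, none of which has a proper nonzero $s$-invariant subcocycle.

**Proposition 3.4.** *Direct sums, tensor products and exterior powers of $s$-semisimple cocycles are $s$-semisimple. Every subcocycle of an $s$-semisimple cocycle is $s$-invariant and has a complementary subcocycle.*

*Proof.* We use two classical theorems.

- **Tannakian duality** [DM, Theorem 2.11]. A rigid abelian tensor category with $\operatorname{End}(\mathbf 1)=\mathbb R$ and an exact faithful $\mathbb R$-linear tensor functor to finite-dimensional real vector spaces is tensor equivalent to the category of finite-dimensional representations of an affine group scheme over $\mathbb R$.
- **Chevalley's theorem.** In characteristic zero, tensor products of finite-dimensional semisimple representations of such a group are semisimple. Indeed, the image of the group in a semisimple representation has reductive identity component, so all representations of that image are semisimple [M, Chapter 22].

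Consider the category of cocycles with an $s$-holonomy. Morphisms have constant rank, so this category is abelian, with kernels and cokernels taken fiberwise. Fiberwise tensor products and duals make it a rigid tensor category. An endomorphism of the unit object is a continuous $\sigma$-invariant function, hence a constant. Taking the fiber at one chosen point is an exact tensor functor, and it is faithful by constancy of rank.

The semisimple objects of this category are the $s$-semisimple cocycles. The first assertion follows, because exterior powers are direct summands of tensor powers. As in any abelian category, subobjects of semisimple objects are semisimple and have complements.

It remains to show that a subcocycle $F$ of rank $f\ge1$ in an $s$-semisimple $V$ is $s$-invariant. Apply Lemma 3.2 to $L=\wedge^fF\subset\wedge^fV$. The object $L\oplus N$ is semisimple, so $N$ has an $s$-invariant complement $T$ in it, of rank one. Lemma 3.2(ii) gives $T=L$. Thus $H$ preserves $\wedge^fF$, and hence preserves $F$. ∎

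**Proof of Theorem 1.** Let $(S_i)$ be a maximal chain of $s$-invariant subcocycles. Each quotient $S_i/S_{i-1}$ inherits an $s$-holonomy and has no proper nonzero $s$-invariant subcocycle. By Proposition 3.4 it is simple. So $(S_i)$ is a composition series.

Let $(F_j)$ be any composition series. By Lemma 3.3, every $S_i\cap F_j$ is a subcocycle. The sum $(S_{i-1}\cap F_j)+(S_i\cap F_{j-1})$ has constant rank, since its summands intersect in $S_{i-1}\cap F_{j-1}$. Hence
$$X_{ij}=\frac{S_i\cap F_j}{(S_{i-1}\cap F_j)+(S_i\cap F_{j-1})}$$
is a cocycle.

For fixed $i$, the $X_{ij}$ are the successive quotients of the filtration of $S_i/S_{i-1}$ by the images of the $S_i\cap F_j$. By simplicity, exactly one of them is nonzero, and it is Hölder conjugate to $S_i/S_{i-1}$. In the same way, for fixed $j$, exactly one $X_{ij}$ is nonzero, and it is Hölder conjugate to $F_j/F_{j-1}$.

This matches the factors of the two series bijectively. It proves uniqueness, and it gives each $F_j/F_{j-1}$ an $s$-holonomy. Reversing time gives each a $u$-holonomy. ∎

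## 4. Closing orbit segments

In this section, $A=A_1\oplus\dots\oplus A_r$, where each $A_a$ is simple, has rank $d_a$, and has holonomies. Give $A$ the direct sum holonomies. It is then both $s$-semisimple and $u$-semisimple.

Let $\mathcal R$ be the finite set of representations $\tau(g)=\wedge^tg_a$, for $1\le a\le r$ and $1\le t\le d_a$, of block diagonal matrices $g=g_1\oplus\dots\oplus g_r$.

Let $\mathcal G(x,y)$ be the set of maps $V_x\to V_y$ obtained by composing finitely many holonomies and maps $A(z)^{\pm1}$ along a chain of fibers. It contains every $B_{x,y}(w)$. The set $\Gamma_x=\mathcal G(x,x)$ is a group.

**Lemma 4.1.** *(i) Every $\tau\in\mathcal R$ is a completely reducible representation of $\Gamma_x$.*

*(ii) The matrices $B_{x,y}(w)$, with $w$ a word from $x$ to $y$, are Zariski dense in $\mathcal G(x,y)$.*

*Proof.* (i) Let $E$ be a $\tau(\Gamma_x)$-invariant subspace. Then $E(y)=\tau(g)E$ does not depend on the choice of $g\in\mathcal G(x,y)$. Locally we may take $g=B_{x,y}(w)$ with $w$ fixed, so $E(\cdot)$ is a subcocycle of $\tau(A)$. By Proposition 3.4 and its $u$-version, it has a complementary subcocycle preserved by both holonomies. The fiber of that complement at $x$ is $\tau(\Gamma_x)$-invariant.

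(ii) Let $f$ be a polynomial of degree at most $D$ vanishing on every $B_{x,y}(w)$. Put $W=\bigoplus_{j=0}^D(V^{\oplus d})^{\otimes j}$. Regard the standard basis as a vector $\epsilon\in V_x^{\oplus d}$, and set $v=\sum_j\epsilon^{\otimes j}\in W_x$. Then $f(g)=\varphi(g\cdot v)$ for some linear functional $\varphi$.

For $y'\in\Sigma$, define
$$E(y')=\operatorname{span}\{B_{x,y'}(w)\cdot v:\ w\text{ a word from }x\text{ to }y'\}\subset W_{y'}.$$
By (2) and Lemma 3.1, $E$ is an $s$-invariant subcocycle. Since $W$ is $u$-semisimple, the $u$-version of Proposition 3.4 shows that $E$ is also $u$-invariant. The word of length zero shows that $v\in E(x)$. Hence $g\cdot v\in E(y)$ for all $g\in\mathcal G(x,y)$. As $\varphi$ vanishes on $E(y)$, the polynomial $f$ vanishes on $\mathcal G(x,y)$. ∎

**Proposition 4.2.** *There is $k$ such that every $(x,n)$ has a $k$-closing $(q,m)$ with*
$$\rho(\tau(A^m(q)))\ge k^{-1}\|\tau(A^n(x))\|\qquad\text{for all }\tau\in\mathcal R.$$

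*Proof.* Suppose that, for each $j$, the statement with $k=j$ fails for some $(x^{(j)},n_j)$. Segments of bounded length satisfy the statement for all large $k$, so $n_j\to\infty$. We pass to subsequences below without changing the indices $j$.

We may assume that $x^{(j)}\to x$ and $\sigma^{n_j}x^{(j)}\to y$, and that each $w_j=x^{(j)}_0\dots x^{(j)}_{n_j}$ is a word from $x$ to $y$. Put
$$z_j=z(x,w_j,y),\qquad g_j=B_{x,y}(w_j).$$
Then $z_j\to x$ and $\sigma^{n_j}z_j\to y$. By (1), $\|\tau(g_j)\|\asymp\|\tau(A^{n_j}(x^{(j)}))\|$.

*Step 1: choosing a return word.* Let $\Gamma^0$ be the identity component of $\Gamma_x$ in the Zariski topology. It is an open, irreducible, normal subgroup of finite index. After passing to a subsequence, there is $g\in\mathcal G(x,y)$ such that $g^{-1}g_j\in\Gamma^0$ for all $j$, and
$$\frac{\tau(g^{-1}g_j)}{\|\tau(g_j)\|}\longrightarrow M_\tau\ne0\qquad(\tau\in\mathcal R).$$

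The limit $M_\tau$ lies in the algebra $\mathfrak A_\tau=\operatorname{span}\tau(\Gamma^0)$. By Lemma 4.1(i) and Clifford's theorem on normal subgroups, $\tau(\Gamma^0)$ acts completely reducibly. So $\mathfrak A_\tau$ is semisimple.

The form $(X,Y)\mapsto\operatorname{tr}(XY)$ is nondegenerate on $\mathfrak A_\tau$. Indeed, its kernel is an ideal whose elements $X$ satisfy $\operatorname{tr}X^i=0$ for all $i\ge1$. This is a nil ideal, hence zero.

Consequently, none of the polynomials $h\mapsto\operatorname{tr}(\tau(h)M_\tau)$ vanishes identically on $\Gamma^0$. By irreducibility, they are all nonzero on some nonempty Zariski open subset of $\Gamma^0$. Since $\mathcal G(y,x)g=\Gamma_x$, Lemma 4.1(ii) gives a word $u$ from $y$ to $x$ such that
$$\operatorname{tr}\big(\tau(B_{y,x}(u)g)M_\tau\big)\neq0\qquad(\tau\in\mathcal R).\tag{5}$$

*Step 2: closing up.* Let $q_j$ be the periodic point that repeats $w_ju$. Put $l=|u|$ and $\zeta=z(y,u,x)$. Then $\sigma^{n_j}q_j\to\zeta$ and $q_j\to\sigma^l\zeta$.

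Let $z_j'$ have the past of $q_j$ and the future of $z_j$. Then $z'_j\to\sigma^l\zeta$ and $\sigma^{n_j}z'_j\to y$. Formula (1) and continuity of the holonomies give
$$A^{n_j}(q_j)=K_jg_jK_j',\qquad K_j\to H^u_{y,\zeta},\qquad K'_j\to H^s_{\sigma^l\zeta,x}.$$
So $A^{n_j+l}(q_j)$ is conjugate, by the block diagonal matrix $K_j'$, to $B_jg_j$, where
$$B_j=K'_jA^l(\sigma^{n_j}q_j)K_j\longrightarrow B_{y,x}(u).$$

Hence $\operatorname{tr}\tau(A^{n_j+l}(q_j))/\|\tau(g_j)\|$ converges to the nonzero number in (5). The spectral radius is at least the absolute value of the trace divided by the dimension. So there is $c>0$ such that, for all large $j$ and all $\tau\in\mathcal R$,
$$\rho(\tau(A^{n_j+l}(q_j)))\ge c\,\|\tau(A^{n_j}(x^{(j)}))\|.$$
For large $j>\max(l,1/c)$, this contradicts the choice of $(x^{(j)},n_j)$. ∎

## 5. Proofs of Theorems 2 and 3

In this section and the next, we use a frame in which $A$ is block upper triangular with block diagonal part $A_{ss}$.

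**Proof of Theorem 2(a).** By Theorem 1, Proposition 4.2 applies to $A_{ss}$. For every $k$-closing, (1) gives the reverse bound
$$\rho(\tau(A_{ss}^m(q)))\le\|\tau(A_{ss}^m(q))\|\lesssim\|\tau(A_{ss}^n(x))\|.$$
Thus the closing from Proposition 4.2 satisfies, for all $a$ and $t$,
$$\sum_{i\le t}\chi_i(A_a^m(q))=\sum_{i\le t}\mu_i(A_a^n(x))+O(1).$$
Taking differences in $t$ gives $\chi(A_a^m(q))=\mu(A_a^n(x))+O(1)$.

The vectors $\chi(A^m(q))$ and $\mu(A_{ss}^n(x))$ are obtained by merging these lists over $a$ and sorting. Sorting is 1-Lipschitz, so (a) follows. For several cocycles, apply Proposition 4.2 to the direct sum of all their factors. ∎

**Proof of Theorem 2(b).** Sufficiency follows from (a). Conversely, assume (P). The matrix $\wedge^tA^n(x)$ is block triangular with block diagonal part $\wedge^tA_{ss}^n(x)$. So the closing supplied by (P) satisfies
$$\|\wedge^tA^n(x)\|\lesssim\rho(\wedge^tA^m(q))=\rho(\wedge^tA_{ss}^m(q))\lesssim\|\wedge^tA_{ss}^n(x)\|\le\|\wedge^tA^n(x)\|.$$
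The second comparison uses (1) for $A_{ss}$. Take logarithms and then differences in $t$. Finally, a semisimple $A$ is Hölder conjugate to $A_{ss}$, so it satisfies the condition. ∎

**Proof of Theorem 2(c).** Let $v_1,\dots,v_d$ be the eigenvectors of $P$, in order of decreasing eigenvalue modulus. Let $U$ be a $u$-invariant subcocycle of rank $t$. Then $U(p)$ is spanned by $t$ of these eigenvectors, and
$$H^s_{\sigma^{\ell n}z,p}\,U(\sigma^{\ell n}z)=P^n\psi U(p).$$
As $n\to\infty$, the left side tends to $U(p)$. By the condition on minors, $\psi U(p)$ is transverse to $\langle v_{t+1},\dots,v_d\rangle$. So the right side tends to $\langle v_1,\dots,v_t\rangle$, and this subspace equals $U(p)$. Symmetrically, an $s$-invariant subcocycle of rank $t$ has fiber $\langle v_{d-t+1},\dots,v_d\rangle$ at $p$.

Take maximal chains $(U_j)$ and $(S_j)$ of $u$-invariant and $s$-invariant subcocycles. By the proof of Theorem 1, they are composition series with the same $r$ factors. They therefore divide the ordered eigenvalues of $P$ into the same consecutive groups. Hence $U_j(p)\oplus S_{r-j}(p)=V_p$ for all $j$.

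By Lemma 3.3, $U_j\oplus S_{r-j}=V$ everywhere. It follows that
$$U_j=U_{j-1}\oplus(U_j\cap S_{r-j+1}).$$
So $V$ is a direct sum of subcocycles conjugate to the simple cocycles $U_j/U_{j-1}$. ∎

**Proof of Theorem 3.** Bochi and Gourmelon [BGo, Theorem A] proved that a continuous cocycle over a homeomorphism of a compact space has a dominated splitting of index $i$ if and only if
$$(\mu_i-\mu_{i+1})(A^n(x))\ge c'n-C'$$
for some $c',C'>0$ and all $x$ and $n\geq1$. By Theorem 2(a),
$$(\mu_i-\mu_{i+1})(A_{ss}^n(x))\ge cm-2C\ge cn-2C.$$
So $A_{ss}$ has a dominated splitting of index $i$.

Conjugate $A$ by the constant matrix $\operatorname{diag}(\varepsilon^{-1}I_{d_1},\dots,\varepsilon^{-r}I_{d_r})$. This multiplies the block in position $(a,b)$ by $\varepsilon^{b-a}$. As $\varepsilon\to0$, the conjugates converge uniformly to $A_{ss}$. Domination is $C^0$-open and invariant under conjugacy, so $A$ has a dominated splitting of index $i$.

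For a transitive Anosov diffeomorphism of $X$, take a Markov coding $\pi:\Sigma\to X$ by a transitive subshift [Bo]. It is a Hölder surjective semiconjugacy, and it maps local stable and unstable sets into local stable and unstable manifolds. The limits defining the canonical holonomies converge exponentially on $X$ [KS], hence also for $A\circ\pi$. By §2, $A\circ\pi$ has holonomies.

Periodic points project to periodic points, so $A\circ\pi$ has the periodic gap and is dominated. Its singular value gap descends to $X$ because $\pi$ is onto. The Bochi–Gourmelon criterion finishes the proof. ∎

## 6. Proof of Theorem 4

**Lemma 6.1.** *A point $x$ is regular for $A$ if and only if it is regular for every $A_a$. In that case, $\lambda(A,x)=\lambda(A_{ss},x)$.*

*Proof.* This is classical Lyapunov regularity theory, and we recall the argument. Suppose that $x$ is regular for $A$. By [R, Proposition 1.3], every $v\ne0$ has an exponent $\lim\frac1n\log\|A^n(x)v\|$. Moreover, the vectors of exponent at most $s$, together with $0$, form a subspace of dimension $\#\{i:\lambda_i(A,x)\le s\}$.

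Choose a basis $(e_i)$ adapted both to this filtration and to the block flag, ordered according to the block flag. Let $s_i$ be the exponent of $e_i$, and put $\Delta=\operatorname{diag}(e^{s_i})$. Let $C_n$ have columns $e^{-ns_i}A^n(x)e_i$. Both $\|C_n\|$ and $|\det C_n|$ are $e^{o(n)}$. Hence
$$A^n(x)=C_n\Delta^nC_0^{-1},\qquad\|C_n^{\pm1}\|\le e^{o(n)},$$
and $C_n$ is block upper triangular. Taking diagonal blocks proves regularity for each $A_a$ and the equality of spectra.

Conversely, apply this construction to each $A_a$, and let $C_n$ and $\Delta$ be the resulting direct sums. The matrices $T_n=C_{n+1}^{-1}A(\sigma^nx)C_n$ are upper triangular with diagonal $\Delta$ and norm $e^{o(n)}$. Their exterior powers are triangular too. When an entry of $\wedge^tT_{n-1}\cdots\wedge^tT_0$ is expanded, each nonzero term has fewer than $\binom dt$ off-diagonal factors, and there are polynomially many such terms. Therefore
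$$\|\wedge^t(T_{n-1}\cdots T_0)\|=e^{o(n)}\|\wedge^t\Delta\|^n,$$
the lower bound coming from the diagonal. So $x$ is regular for $A$. ∎

Lemma 6.1 and Theorem 2(a) give the inclusion $\subset$ in Theorem 4.

For the reverse inclusion, let $p_j$ be periodic points such that $\lambda(A,p_j)$ converges. After passing to a subsequence, $\lambda(A_a,p_j)\to\ell^a$ for every $a$. By Lemma 6.1, it suffices to find $x$ with $\lambda(A_a,x)=\ell^a$ for all $a$. We use the notation of §4 for the cocycle $A_{ss}$.

For $\tau(g)=\wedge^tg_a$, put $\ell_\tau=\ell_1^a+\dots+\ell_t^a$. Call $\tau$ a *corner* if $t=d_a$ or $\ell^a_t>\ell^a_{t+1}$. It is enough to arrange that
$$\limsup\tfrac1n\log\|\tau(A_{ss}^n(x))\|\le\ell_\tau\ \text{ for all }\tau,\qquad
\liminf\tfrac1n\log\|\tau(A_{ss}^n(x))\|\ge\ell_\tau\ \text{ for corners}.\tag{6}$$
Indeed, $t\mapsto\log\|\wedge^tg_a\|$ is concave and vanishes at $0$. The function $t\mapsto\ell^a_1+\dots+\ell^a_t$ is affine up to the first corner and between consecutive corners. So the lower bound in (6) extends to all $\tau$.

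**Connecting words.** Let $c_j$ be a period word of $p_j$, and put $P_j=A_{ss}^{|c_j|}(p_j)$. After discarding finitely many $j$, the matrix $\tau(P_j)$ has a unique and simple eigenvalue of maximal modulus for every corner $\tau$. Let $v_j^\tau$ and $\varphi_j^\tau$ be corresponding right and left eigenvectors, with $\varphi_j^\tau(v_j^\tau)=1$.

Fix $o\in\Sigma$ and $g_j\in\mathcal G(p_j,o)$. Taking tensor products over all corners, set
$$\mathbf v_j=\bigotimes_\tau\tau(g_j)v_j^\tau,\qquad\Phi_j=\bigotimes_\tau\varphi_j^\tau\circ\tau(g_j)^{-1}.$$
Then $\Phi_j(\mathbf v_j)=1$. By Ramsey's theorem, along a subsequence the numbers $\Phi_j(\mathbf v_i)$ with $i<j$ are either all zero or all nonzero. The first case would make infinitely many $\mathbf v_j$ linearly independent in a finite-dimensional space. So the second case holds, and we relabel along this subsequence.

Apply Lemma 4.1(ii) to $g_{j+1}^{-1}g_j\in\mathcal G(p_j,p_{j+1})$. It gives a word $u_j$ from $p_j$ to $p_{j+1}$ such that, for all corners,
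$$\varphi_{j+1}^\tau\big(\tau(B_{p_j,p_{j+1}}(u_j))v_j^\tau\big)\ne0.\tag{7}$$

**Concatenation.** We construct words $w_j$ from $p_1$ to $p_j$ such that $Q_j=B_{p_1,p_j}(w_j)$ satisfies, for all corners,
$$\varphi_j^\tau(\tau(Q_j)v_1^\tau)\ne0.\tag{8}$$
Start with $|w_1|=0$. Given $w_j$, we take $w_{j+1}=w_jc_j^Nu_j$ with $N=N_j$ large.

Put $z=z(p_1,w_j,p_j)$, $z'=z(p_1,w_{j+1},p_{j+1})$, $n=|w_jc_j^N|$ and $l=|u_j|$. The holonomy identities give, for every $M\ge0$,
$$B_{p_1,p_{j+1}}(w_{j+1}c_{j+1}^M)=P_{j+1}^MK_NP_j^NQ_j,\tag{9}$$
where
$$K_N=H^s_{\sigma^{n+l}z',p_{j+1}}\,A_{ss}^l(\sigma^nz')\,H^u_{\sigma^nz,\sigma^nz'}\,H^s_{p_j,\sigma^nz}.$$
As $N\to\infty$, we have $\sigma^nz\to p_j$ and $\sigma^nz'\to z(p_j,u_j,p_{j+1})$. So $K_N\to B_{p_j,p_{j+1}}(u_j)$.

Write $\rho_j=\rho(\tau(P_j))$. For a corner $\tau$, (7) and (8) show that
$$\rho_j^{-N}\,\big|\varphi_{j+1}^\tau\big(\tau(K_NP_j^NQ_j)v_1^\tau\big)\big|$$
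has a positive limit as $N\to\infty$. So (8) holds for $j+1$ when $N$ is large. For such $N$, the image of (9) under a corner $\tau$ also has norm at least $C_j^{-1}\rho_j^N\rho_{j+1}^M$. Under any $\tau\in\mathcal R$, its norm is at most $C_j(1+N+M)^{C_j}\rho_j^N\rho_{j+1}^M$. Here $C_j$ does not depend on $N$ or $M$.

Let
$$\varepsilon_j=\frac1j+\sup_{i\ge j,\ \tau\in\mathcal R}\left|\frac{\log\rho(\tau(P_i))}{|c_i|}-\ell_\tau\right|,$$
so that $\varepsilon_j\to0$. By the two norm bounds and (1), we can choose $N_j$ so large that the following holds. Let $M\ge0$, let the future of $x$ begin with $w_{j+1}c_{j+1}^M$, and let
$$0\le n-|w_{j+1}c_{j+1}^M|\le|c_{j+1}|+|u_{j+1}|.$$
Then $\frac1n\log\|\tau(A_{ss}^n(x))\|$ is at most $\ell_\tau+\varepsilon_j$ for all $\tau$, and at least $\ell_\tau-\varepsilon_j$ for corners. This choice is possible because the remaining errors are $O(1+\log n)$, with constants independent of $N$ and $M$, while $n\ge N$.

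Finally, take $x$ whose future begins with every $w_j$. Each $n$ between $|w_{j+1}|$ and $|w_{j+2}|$ is covered by the preceding estimate, for some $M\le N_{j+1}$. So $x$ satisfies (6). ∎

## 7. Proof of Theorem 5

We conjugate a constant cocycle by a map of low regularity. The map is chosen so that the resulting cocycle is more regular than the conjugacy.

Put $\xi=2^{-\alpha/2}$. Since $\frac12<\kappa\leq 1$, we can choose $r$ with $\xi^{2\kappa}<r<\xi$, and then $\xi^2<r$. For a small $\eta>0$, a column vector $a\in\mathbb R^2$ and a row vector $b\in\mathbb R^2$, set
$$J=\begin{pmatrix}1&\eta\\0&1\end{pmatrix},\quad
D=\begin{pmatrix}J&0\\0&r\end{pmatrix},\quad
U(a)=\begin{pmatrix}I&a\\0&1\end{pmatrix},\quad
L(b)=\begin{pmatrix}I&0\\b&1\end{pmatrix}.$$
For $k\ge0$, let
$$a_k=\eta r^kJ^{-k}\binom01,\qquad b_k=\eta r^k\,(1,0)\,J^{-k}.$$
Both have norm $O(\eta\xi^k)$. For real $s$,
$$DU(sa_{k+1})D^{-1}=U(sa_k),\qquad DL(sb_k)D^{-1}=L(sb_{k+1}).\tag{10}$$
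For $x\in\{0,1\}^{\mathbb Z}$, define
$$C(x)=\prod_{k=1}^\infty U(x_ka_k)L(x_{-k}b_k),\qquad A(x)=C(\sigma x)\,D\,C(x)^{-1},$$
with $k$ increasing from left to right in the product.

We use the following elementary estimate. If $\sum\|E_i\|=O(\xi^n)$, then, for any order of the factors,
$$\prod(I+E_i)=I+\sum E_i+O(\xi^{2n}).\tag{11}$$

**Regularity and bunching.** Write $u_k=U(x_{k+1}a_k)$ and $l_k=L(x_{1-k}b_k)$. By (10),
$$C(\sigma x)=\prod_{k\ge1}u_kl_k,\qquad DC(x)D^{-1}=\prod_{k\ge1}u_{k-1}l_{k+1}.$$
For $n\ge3$, put $T_n=\prod_{k\ge n}u_kl_k$. Reordering the tail by (11) gives
$$C(\sigma x)=\Big(\prod_{k=1}^{n-1}u_kl_k\Big)T_n,\qquad
DC(x)D^{-1}=\Big(\prod_{k=1}^{n-2}u_{k-1}l_{k+1}\Big)u_{n-2}u_{n-1}T_n+O(\xi^{2n}).$$
The factor $T_n$ cancels in $A(x)=C(\sigma x)\big(DC(x)D^{-1}\big)^{-1}D$. So, up to an error $O(\xi^{2n})=O(2^{-\alpha n})$, the matrix $A(x)$ depends only on $x_{-n},\dots,x_n$. Hence $A$ is $\alpha$-Hölder.

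As $\eta\to0$, the cocycle $A$ converges uniformly to $\operatorname{diag}(1,1,r)$. Since $r^{-1}<2^{\kappa\alpha}$, it is $\kappa$-bunched for small $\eta$. Fix such an $\eta$.

**Canonical holonomies.** Let $y\in W^s_{loc}(x)$. In $C(\sigma^nx)$ and $C(\sigma^ny)$, all factors with $k\le n$ agree, and so do all the $U$-factors. By (11) and (10),
$$D^{-n}C(\sigma^ny)^{-1}C(\sigma^nx)D^n=L\Big(\sum_{k\ge1}(x_{-k}-y_{-k})b_k\Big)+O(nr^{-n}\xi^{2n}).$$
The error tends to zero. This computation and its time reversal give, on local stable and unstable sets respectively,
$$C(y)^{-1}H^s_{x,y}C(x)=L\Big(\sum_{k\ge1}(x_{-k}-y_{-k})b_k\Big),\qquad
C(y)^{-1}H^u_{x,y}C(x)=U\Big(\sum_{k\ge1}(x_k-y_k)a_k\Big).$$
From now on we work in the frame $C$. In it, the cocycle is the constant $D$. All stable holonomies, local or global, have the form $L(\cdot)$, and all unstable ones have the form $U(\cdot)$.

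**Irreducibility.** An invariant $\alpha$-Hölder subbundle $F$ of the original cocycle is preserved by the canonical holonomies. Indeed, for $y\in W^s_{loc}(x)$, the distance from $A^n(y)^{-1}A^n(x)F(x)$ to $F(y)$ is
$$O\big(\|A^n(y)\|\,\|A^n(y)^{-1}\|\,2^{-\alpha n}\big),$$
which tends to zero. The unstable case is symmetric.

Let $p=0^\infty$, and let $z$ have a single $1$, at position $1$. Then $F(p)$ is invariant under $D$ and under
$$M=H^s_{\sigma^2z,p}A^2(z)H^u_{p,z}=L(b_1)D^2U(-a_1).$$
The proper nonzero $D$-invariant subspaces are $\langle e_1\rangle$, $\langle e_1,e_2\rangle$, $\langle e_3\rangle$ and $\langle e_1,e_3\rangle$. The $e_3$-component of $Me_1$ is $\eta r\ne0$, which excludes the first two. The $e_2$-component of $Me_3$ is $-\eta r\neq0$, which excludes the last two. So $A$ is irreducible.

**Failure of spannability and of (P).** Every matrix $L(b)D^nU(a)$ sends $e_1$ into $\langle e_1,e_3\rangle$. So $A$ is not spannable. Finally, for every $x$,
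$$\mu_1(A^n(x))=\log\|D^n\|+O(1)=\log n+O(1),$$
whereas $\chi_1(A^m(q))=0$ whenever $\sigma^mq=q$. Thus (P) fails, even if $q$ is not required to shadow $x$. ∎
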